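# Undecidability of Causal Identification from Studies That Measure Different Variables

Claude

*Autonomous unpublished manuscript*

## Abstract

Causal effects must often be learned by combining studies, none of which records every variable. It has been an open problem to find an algorithm that takes a causal graph and a list of available distributions and decides whether a given effect is nonparametrically identified. The do-calculus was recently shown to be insufficient for this task. In this paper, we prove that no such algorithm exists. The result holds for strictly positive laws, for two-layer graphs without hidden variables, and when all available distributions are observational margins. The identified instances are not even recursively enumerable, so no extension of the do-calculus with checkable derivations is complete. The proof builds on an idea from shadow variable methods: a function that solves an integral equation can be replaced by any other solution inside a functional that has a representer. We show that sequences of such replacements simulate a Turing machine. The construction is applied to average treatment effects and to the determinacy of database queries under bag semantics.

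## 1 Introduction

Identification analysis asks whether a causal quantity is determined by the available distributions, given the assumptions encoded in a graph. When the joint law of the observed variables is available, the question has a complete algorithmic answer, and the do-calculus derives every identified effect (Huang and Valtorta, 2006; Shpitser and Pearl, 2006). A complete algorithm is also known for arbitrary collections of experiments, provided that each experiment records all the observable variables (Lee et al., 2019; Kivva et al., 2022).

In practice, different studies record different variables. One survey may contain laboratory measurements and diagnoses, while another contains diagnoses and lifestyle. Lee and Bareinboim (2020) formalized this setting as identification under partial observability and gave a sufficient criterion and an algorithm. Tikka et al. (2021) developed a search over do-calculus derivations that accepts such inputs. Most recently, Kivva et al. (2026), who call the problem universal identifiability, found a query that is identified from three bivariate margins but cannot be derived by the do-calculus. This leaves open whether a richer calculus, or any other algorithm, is complete.

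A related difficulty arises with nonignorable missing data, where a shadow variable yields an integral equation for an unknown function (D'Haultfoeuille, 2010). Shan et al. (2024) estimate path-specific effects in this setting. Following Ai and Chen (2003), they measure the error in the unknown function by a weak pseudo-metric, which sees only its conditional expectation given observed variables. A Riesz representer then carries this error to the effect of interest. The argument has a consequence for identification: two functions at pseudo-distance zero give the same value to every functional that has a representer (Severini and Tripathi, 2012; Li et al., 2023).

In this paper, we use that principle to settle the completeness problem in the negative. Each study allows a block of conditional distributions from one model to be exchanged for the same block from an observationally equivalent model, with the rest of the graph acting as the representer. We perform these exchanges on a ring made of many copies of the graph, which provides unbounded room for computation. A trace identity carries the conclusion back to the original graph. From any Turing machine, we thereby construct an instance that is identified if the machine accepts and is not identified if it rejects.

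Several ingredients have precedents. Alternating exchanges between two models appear in the zigzag theorem of Isbell (1966). They also appear in the two-colour arguments by which Gogacz and Marcinkowski (2015, 2016) proved that query determinacy is undecidable under set semantics. Those results concern the existence of tuples, whereas we must compare the numerical values of strictly positive laws. Replicating a causal graph is the basis of the inflation technique (Wolfe et al., 2019). The simulation of machines by rewriting rules is due to Post (1947), and certifying non-derivability by finite models goes back to Gurevich (1966). Our sign construction is a version of the parity arguments of Shpitser and Pearl (2006).

Section 2 defines the problem and the designs that we use. Section 3 gives one condition for identification and one for its failure. Section 4 states the main theorem, Section 5 gives two applications, and Section 6 discusses the scope of the results. All proofs are in the supplementary material.

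## 2 Setup

An *instance* consists of a directed acyclic graph $\mathcal G$, a finite list of sets of variables called *studies*, and a *target* set of variables. We consider laws that satisfy the following assumptions.

**Assumption 1 (Markov factorization).** The law factorizes according to $\mathcal G$.

**Assumption 2 (Positivity).** Every variable has a finite state space, and the law is strictly positive.

The target is *identified* if any two such laws on the same state spaces that agree on the margin of every study also agree on the margin of the target. As usual in nonparametric identification, the state spaces are not part of the instance. The general problem also allows hidden variables, experimental inputs and interventional queries. It therefore suffices to prove undecidability for this special case.

We use graphs with two layers. Let $(V,\mathcal E)$ be a connected undirected graph, and let $\mathcal E(v)$ be the set of edges at $v$. Each edge $e$ carries a root variable $X_e$. Each vertex $v$ carries a variable $Y_v$ whose parents are $X_{\mathcal E(v)}$. For $W\subseteq V$, let $I(W)$ be the set of edges with both ends in $W$, and let $\partial W$ be the set of edges with exactly one end in $W$.

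A *design* is such a graph together with a family $\mathcal W$ of vertex sets, called *blocks*, each of which induces a connected subgraph. Its studies and target are

$$
\text{studies: }\ X_{\mathcal E}\ \text{ and }\ (Y_W,X_{\partial W})\ \text{ for } W\in\mathcal W;\qquad \text{target: }\ Y_V .
$$

Thus the study for $W$ does not record the roots $X_{I(W)}$ inside the block.

**Example 1 (A path).** Let $V=\{1,2,3\}$, with edges $12$ and $23$, and let the blocks be $\{1,2\}$, $\{2\}$ and $\{2,3\}$. The corresponding studies are $(Y_1,Y_2,X_{23})$, $(Y_2,X_{12},X_{23})$ and $(Y_2,Y_3,X_{12})$. In the first study, $Y_2$ acts as a shadow variable for the unrecorded $X_{12}$. The conditional law of $Y_1$ given $X_{12}$ solves an integral equation, whose solution need not be unique.

**Example 2 (Ring designs).** Let $\Gamma$ be a finite alphabet and let $N\ge3$. The graph $\mathcal N_N$ has *hubs* $c_j$, $j\in\mathbb Z_N$, joined in a cycle. For each $a\in\Gamma$, a *leaf* $(j,a)$ is attached to $c_j$. A hub together with its leaves is a *cell*. For $D\subseteq\Gamma$, write

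$$
W_j(D)=\{c_j\}\cup\{(j,a):a\notin D\}.
$$

A *template* is either a set $D\subseteq\Gamma$ or a pair $(D,D')$ of such sets. Its block at position $j$ is $W_j(D)$ or $W_j(D)\cup W_{j+1}(D')$, respectively. The *ring design* of a finite list of templates has graph $\mathcal N_3$ and contains the blocks of these templates at all three positions.

## 3 Identification

### 3.1 Integral equations and exchanges

Let the $X_e$ be independent, with strictly positive laws on finite sets. For a family $g=(g_v)_{v\in V}$ of real functions $g_v(X_{\mathcal E(v)})$, define

$$
\Phi_W(g)=E\Big\{\prod_{v\in W}g_v(X_{\mathcal E(v)})\,\Big|\,X_{\partial W}\Big\}.
$$

In particular, $\Phi_V(g)$ is a number. The following lemma is proved in Appendix A.

**Lemma 1.** *The target of a design is identified if and only if, for all such root laws and all families $g^0$ and $g^1$, the equations*

$$
\Phi_W(g^0)=\Phi_W(g^1),\qquad W\in\mathcal W, \tag{1}
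$$

*imply $\Phi_V(g^0)=\Phi_V(g^1)$.*

Equation (1) says that the two products over $W$ are at distance zero in the weak pseudo-metric given by conditioning on $X_{\partial W}$. Let $Z$ be any further variables such that $X_{I(W)}$ is independent of $(X_{\partial W},Z)$. Conditioning on $(X_{\partial W},Z)$ shows that, for every bounded function $\varrho$,

$$
E\Big\{\varrho(X_{\partial W},Z)\prod_{v\in W}g^0_v\Big\}
=E\Big\{\varrho(X_{\partial W},Z)\prod_{v\in W}g^1_v\Big\}. \tag{2}
$$

The representer $\varrho$ may itself contain factors from both families. In Example 1, applying (2) to the three blocks in turn gives

$$
E(g_1^0g_2^0g_3^0)=E(g_1^1g_2^1g_3^0)=E(g_1^1g_2^0g_3^0)=E(g_1^1g_2^1g_3^1).
$$

The target is therefore identified without any completeness condition.

### 3.2 Ring designs

To keep track of exchanges, label each vertex $0$ or $1$ according to the family from which its factor is taken. The *state* of a cell is a pair $(i,\Delta)\in\Omega=\{0,1\}\times2^\Gamma$. Here $i$ is the label of the hub, and $\Delta$ is the set of letters whose leaves have the other label.

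An exchange reverses the labels on a block whose vertices all have the same label. In terms of states, the templates $D$ and $(D,D')$ permit the following *moves* on one cell and on two adjacent cells:

$$
\begin{aligned}
(i,\Delta)&\ \longleftrightarrow\ (1-i,\,D\setminus\Delta), && \Delta\subseteq D,\\
(i,\Delta)(i,\Delta')&\ \longleftrightarrow\ (1-i,\,D\setminus\Delta)(1-i,\,D'\setminus\Delta'), && \Delta\subseteq D,\ \Delta'\subseteq D'.
\end{aligned}\tag{3}
$$

The next two propositions are proved in Appendix B.

**Proposition 1.** *Suppose that, for all sufficiently large $N$, moves transform the cyclic word $(0,\emptyset)^N$ into $(1,\emptyset)^N$. Then the target of the ring design is identified.*

The design itself has only three cells, but Proposition 1 allows arbitrarily many. This is the source of undecidability.

**Proposition 2.** *Suppose that there is a regular language $\mathcal L\subseteq\Omega^*$ such that*

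1. *applying a move to one letter, or to two consecutive letters, of a word in $\mathcal L$ gives a word in $\mathcal L$;*
2. *the empty word is in $\mathcal L$, and $w\in\mathcal L$ if and only if $(0,\emptyset)w\in\mathcal L$;*
3. *no word in $\mathcal L$ contains $(1,\emptyset)$.*

*Then the target of the ring design is not identified.*

## 4 Undecidability and its consequences

### 4.1 Main result

Let $\mathsf M$ be a deterministic Turing machine with a one-way infinite tape. It has an initial state $q_0$ and two other distinguished states, an accepting state $q_+$ and a rejecting state $q_-$, in which it halts. The first square holds the symbol $\triangleright$. The other squares hold symbols of an alphabet $\Sigma$, and initially they all hold the blank $\square\in\Sigma$.

The head starts on $\triangleright$. When it reads $\triangleright$, it leaves that symbol in place and moves right. Elsewhere it writes a symbol of $\Sigma$ and moves left or right. The transition function $\delta$ is defined whenever the state is not $q_+$ or $q_-$.

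We add an end marker $\dashv$ and two further letters $\bullet$ and $F$. The alphabet $\Theta$ consists of $\bullet$, $F$, the symbols $a\in\Sigma\cup\{\triangleright,\dashv\}$, and the pairs $(q,a)$ of a machine state and such a symbol. Consider the following *rules*, each of which has two sides of length two:

- **(R1)** $\bullet\,\bullet\leftrightarrow(q_0,\triangleright)\dashv$.
- **(R2)** $(q,a)\,b\leftrightarrow a'\,(q',b)$, if $\delta(q,a)=(q',a',\text{right})$ and $b\in\Sigma\cup\{\dashv\}$.
- **(R3)** $b\,(q,a)\leftrightarrow(q',b)\,a'$, if $\delta(q,a)=(q',a',\text{left})$ and $b\in\Sigma\cup\{\triangleright\}$.
- **(R4)** $(q,\dashv)\,\bullet\leftrightarrow(q,\square)\dashv$, for every state $q$.
- **(R5)** $f\,b\leftrightarrow F\,F$, for every $b\in\Theta$, where $f$ is $F$ or a pair $(q_+,a)$.

Rule (R1) starts a computation, (R2) and (R3) run it, and (R4) extends the tape. Rule (R5) erases everything after acceptance.

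Let $\Gamma$ consist of $\Theta$, two new letters $F_1$ and $F_2$, and two new letters $r^L$ and $r^R$ for each individual rule $r$. The templates are:

- **(T1)** $\{\bullet\}$.
- **(T2)** $(\{a_1,r^L\},\{a_2,r^R\})$, for each rule $r$ and each side $a_1a_2$ of $r$.
- **(T3)** $\{F,F_1\}$, $\{F_1,F_2\}$ and $\{F_2,F\}$.

Let $\mathcal D(\mathsf M)$ be the resulting ring design. It is computable from $\mathsf M$, and each of its variables is recorded in at least one study. The following theorem is proved in Appendix C.

**Theorem 1.** *If $\mathsf M$ accepts, the target of $\mathcal D(\mathsf M)$ is identified. If $\mathsf M$ rejects, it is not identified, even when all the $Y_v$ are binary. Consequently, no algorithm decides whether the target of an instance is identified.*

### 4.2 Consequences

**Corollary 1.** *The set of identified instances is not recursively enumerable. Moreover, no computable function of an instance bounds the number of states needed to exhibit its non-identification.*

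**Remark 4.1.** Consider any sound calculus whose derivations are finite and can be checked by an algorithm. The instances that it proves to be identified form a recursively enumerable set. By Corollary 1, it misses infinitely many identified instances. The incompleteness found by Kivva et al. (2026) therefore cannot be repaired by adding rules, including rules that solve integral equations.

**Remark 4.2.** Theorem 1 does not depend on Assumption 2. Appendix D shows that, when $\mathsf M$ accepts, the target is identified among all Markov laws on standard Borel spaces, whether positive or not. The counterexamples for a rejecting machine are finite and strictly positive. Undecidability thus holds for every class of laws between these two.

## 5 Application to treatment effects and database queries

The target in Theorem 1 is an observational margin. The same conclusion holds for causal effects.

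**Corollary 2.** *No algorithm decides either of the following questions for graphs without hidden variables.*

1. *Is the joint law of a set of outcomes under an intervention on a binary treatment identified from given observational margins?*
2. *Is the average effect of a binary treatment on a single binary outcome identified from given observational margins and one experimental distribution?*

The construction also applies outside statistics. Under bag semantics, a conjunctive query returns each answer with its multiplicity. A list of views *determines* a query if any two finite databases that agree on the views also agree on the query. Kwiecień et al. (2022) proved that determinacy is decidable when the views and the query are all Boolean, and when they are all path queries. To our knowledge, the case of general conjunctive queries has remained open.

**Corollary 3.** *Determinacy of conjunctive queries under bag semantics is undecidable. This holds even if the query is Boolean and no relation symbol is repeated within the query or within any view.*

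The three corollaries are proved in Appendix D.

## 6 Discussion

We have shown that the completeness theorems of causal identification cannot be extended to studies that record arbitrary sets of variables. The obstruction requires no hidden variables, experiments or zero probabilities. It comes from the elementary exchange (2).

The result is a worst-case statement about graphs. If the sizes of all state spaces are given, identification is decidable by real quantifier elimination. Our designs also rely on an undirected cycle and on hubs with many parents. We have not determined whether the problem is decidable for polytrees, or for a bounded number of studies. Complete algorithms must be sought within restricted classes of this kind.

## Supplementary Material

**Outline.** Appendix A proves Lemma 1. Appendix B proves Propositions 1 and 2. Appendix C proves Theorem 1. Appendix D proves the corollaries and the claim in Remark 4.2.

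### Appendix A. Proof of Lemma 1

Suppose that the stated implication holds, and let $P^0$ and $P^1$ agree on all studies. They give the same law to $X_{\mathcal E}$. Fix a value $y$ of $Y_V$ and put $g^i_v=P^i(Y_v=y_v\mid X_{\mathcal E(v)})$. The $Y_v$ are conditionally independent given the roots, so

$$
\Phi_W(g^i)=P^i(Y_W=y_W\mid X_{\partial W}).
$$

Hence (1) holds. The implication gives $P^0(Y_V=y)=P^1(Y_V=y)$.

Conversely, suppose that the implication fails for root variables $\xi_e$ and families $g^0,g^1$. Let the $\sigma_e$ be independent uniform signs, independent of the $\xi_e$, and put $X_e=(\xi_e,\sigma_e)$. Choose $\epsilon>0$ such that $\epsilon|g_v^i|\le1/2$ for all $i$ and $v$. Define $P^i$ by

$$
P^i(Y_v=y\mid X_{\mathcal E(v)})=\frac12\Big\{1+y\,\epsilon\,g^i_v(\xi_{\mathcal E(v)})\prod_{e\in\mathcal E(v)}\sigma_e\Big\},\qquad y\in\{-1,1\}.
$$

Both laws satisfy Assumptions 1 and 2, and they agree on $X_{\mathcal E}$.

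Let $W\in\mathcal W\cup\{V\}$ and $U\subseteq W$. The sign of an edge in $I(U)$ occurs twice in a product over $U$ and cancels. Therefore

$$
E^i\Big(\prod_{v\in U}Y_v\,\Big|\,X_{\partial W}\Big)
=\epsilon^{|U|}E\Big\{\prod_{v\in U}g^i_v\prod_{e\in\partial U}\sigma_e\,\Big|\,X_{\partial W}\Big\}. \tag{A.1}
$$

If $\emptyset\ne U\ne W$, then some edge of $\partial U$ lies in $I(W)$, because $W$ is connected. The sign of that edge is independent of all the other root components, so (A.1) is zero. If $U=W$, then (A.1) equals $\epsilon^{|W|}\Phi_W(g^i)\prod_{e\in\partial W}\sigma_e$.

These moments determine the conditional law of $Y_W$. By (1), $P^0$ and $P^1$ therefore agree on every study. Taking $U=W=V$ gives

$$
E^i\Big(\prod_{v\in V}Y_v\Big)=\epsilon^{|V|}\Phi_V(g^i), \tag{A.2}
$$

which differs between the two laws. $\blacksquare$

### Appendix B. Ring designs

#### B.1 Proof of Proposition 1

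We verify the implication in Lemma 1. Let $g^0$ and $g^1$ satisfy (1) on $\mathcal N_3$.

For $N=3k$, reducing cell indices modulo 3 maps $\mathcal N_N$ onto $\mathcal N_3$. This map is a bijection on the edges at each vertex. Write $\bar v$ and $\bar e$ for the images of $v$ and $e$. Attach independent variables $\tilde X_e$ to the edges of $\mathcal N_N$, with $\tilde X_e$ distributed as $X_{\bar e}$.

A cyclic word $s\in\Omega^N$ assigns a label $i(v)$ to every vertex of $\mathcal N_N$. Define

$$
H(s)=E\prod_v g^{i(v)}_{\bar v}(\tilde X_{\mathcal E(v)}).
$$

A move reverses the labels on a block $\tilde W$ of $\mathcal N_N$ on which they are constant, and it changes no other label. Reduction modulo 3 maps $\tilde W$, $I(\tilde W)$ and $\partial\tilde W$ bijectively onto $W$, $I(W)$ and $\partial W$ for some $W\in\mathcal W$. The factors at vertices outside $\tilde W$ do not involve $\tilde X_{I(\tilde W)}$. Taking their product as $\varrho$ in (2) shows that the move preserves $H$. By hypothesis, there is thus a $k_0$ such that

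$$
H\{(0,\emptyset)^{3k}\}=H\{(1,\emptyset)^{3k}\},\qquad k\ge k_0. \tag{B.1}
$$

Let $e_j$ be the edge between $c_j$ and $c_{j+1}$ in $\mathcal N_3$. Define the matrices

$$
K_j^i(x,x')=P(X_{e_j}=x')\,E\Big\{g^i_{c_j}\prod_{a\in\Gamma}g^i_{(j,a)}\,\Big|\,X_{e_{j-1}}=x,\ X_{e_j}=x'\Big\},
$$

and let $K^i=K^i_0K^i_1K^i_2$, which is square. Averaging first over the leaf edges and then over the cycle gives

$$
H\{(i,\emptyset)^{3k}\}=\operatorname{tr}\{(K^i)^k\},\qquad k\ge1.
$$

Let $m_i(\lambda)$ be the algebraic multiplicity of $\lambda\in\mathbb C$ as an eigenvalue of $K^i$. By (B.1),

$$
\sum_{\lambda\ne0}\{m_0(\lambda)-m_1(\lambda)\}\lambda^k=0,\qquad k\ge k_0. \tag{B.2}
$$

The sum has finitely many nonzero terms, and a Vandermonde matrix with distinct nodes is invertible. Hence $m_0(\lambda)=m_1(\lambda)$ for all $\lambda\neq0$. It follows that

$$
\Phi_V(g^0)=\operatorname{tr}K^0=\operatorname{tr}K^1=\Phi_V(g^1).\qquad\blacksquare
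$$

#### B.2 Proof of Proposition 2

For a word $u$ and a language $\kappa$, write $u^{-1}\kappa=\{w:uw\in\kappa\}$. Let $\mathcal R$ be the set of nonempty languages of the form $u^{-1}\mathcal L$. It is finite by the Myhill–Nerode theorem (Hopcroft and Ullman, 1979), and it contains $\mathcal L$. For $u\in\Omega^*$, define the matrix

$$
B(u)_{\kappa,\kappa'}=1\{u^{-1}\kappa=\kappa'\},\qquad\kappa,\kappa'\in\mathcal R .
$$

Then $B(uu')=B(u)B(u')$, because $(uu')^{-1}\kappa=u'^{-1}(u^{-1}\kappa)$ and an empty language stays empty.

If $u\leftrightarrow u'$ is a move, condition 1 gives $u^{-1}\kappa=u'^{-1}\kappa$ for every $\kappa\in\mathcal R$. Hence

$$
B(u)=B(u'). \tag{B.3}
$$

Condition 2 gives $B(0,\emptyset)_{\mathcal L,\mathcal L}=1$, and condition 3 gives $B(1,\emptyset)=0$. All entries are nonnegative, so

$$
\operatorname{tr}\{B(0,\emptyset)^3\}\ge1,\qquad\operatorname{tr}\{B(1,\emptyset)^3\}=0. \tag{B.4}
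$$

Let the root variables be uniform on $\mathcal R$ for the three cycle edges, and uniform on $\{0,1\}$ for the leaf edges. Define

$$
g^i_{(j,a)}(x_a)=1\{x_a=i\},\qquad
g^i_{c_j}\big(\kappa,\kappa',(x_a)_{a\in\Gamma}\big)=B\big(i,\{a:x_a\ne i\}\big)_{\kappa,\kappa'} .
$$

Here $\kappa$ and $\kappa'$ are the values on $e_{j-1}$ and $e_j$, and $x_a$ is the value on the edge to the leaf $(j,a)$.

Consider a block $W=W_j(D)$. Fix the values on $\partial W$ and put $\Delta=\{a\in D:x_a=1\}$. In $\Phi_W(g^i)$, the leaf factors force $x_a=i$ for every $a\notin D$. Up to a common positive constant, $\Phi_W(g^0)$ and $\Phi_W(g^1)$ are therefore the $(\kappa,\kappa')$ entries of $B(0,\Delta)$ and $B(1,D\setminus\Delta)$. These matrices are equal by (3) and (B.3).

For a block with template $(D,D')$, we also average over the edge between the two hubs. Up to a common positive constant, we obtain corresponding entries of

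$$
B(0,\Delta)B(0,\Delta')\qquad\text{and}\qquad B(1,D\setminus\Delta)B(1,D'\setminus\Delta').
$$

These are equal for the same reason. Thus (1) holds.

Finally, $\Phi_V(g^i)$ is a common positive multiple of $\operatorname{tr}\{B(i,\emptyset)^3\}$. By (B.4) and Lemma 1, the target is not identified. The laws constructed in Appendix A have binary $Y_v$. $\blacksquare$

### Appendix C. Proof of Theorem 1

A *configuration* is a word $\triangleright w\dashv$ with $w\in\Sigma^*$, in which exactly one symbol $a$ has been replaced by a pair $(q,a)$. Its *successor* is obtained by applying (R2) or (R3) from left to right. If the pair is $(q,\dashv)$, the successor is instead obtained by appending $\bullet$ and applying (R4).

A configuration whose pair is $(q_\pm,a)$ with $a\ne{\dashv}$ has no successor. Every other configuration has exactly one, and it is at least as long. Starting from $z_0=(q_0,\triangleright)\dashv$, the successors follow the run of $\mathsf M$.

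Throughout this appendix, we write $[i,a]$ for the cell state $(i,\{a\})$.

#### C.1 Accepting machines

Suppose that $\mathsf M$ accepts. Let $N\ge3$ be at least the length of every configuration in its run. On a cyclic word of length $N$, rules (R1)–(R4) transform $\bullet^N$ into a word that contains a pair $(q_+,a)$. Applying (R5) around the cycle then gives $F^N$.

For either label $i$, a rule $r$ with sides $a_1a_2$ and $b_1b_2$ is reproduced by two moves of type (T2):

$$
[i,a_1][i,a_2]\ \longleftrightarrow\ [1-i,r^L][1-i,r^R]\ \longleftrightarrow\ [i,b_1][i,b_2].
$$

Hence moves connect $[i,\bullet]^N$ with $[i,F]^N$. Template (T1) gives $(i,\emptyset)\leftrightarrow[1-i,\bullet]$. The three templates (T3) give

$$
[1,F]\leftrightarrow[0,F_1]\leftrightarrow[1,F_2]\leftrightarrow[0,F].
$$

Combining these, we obtain

$$
(0,\emptyset)^N\to[1,\bullet]^N\to[1,F]^N\to[0,F]^N\to[0,\bullet]^N\to(1,\emptyset)^N .
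$$

Proposition 1 shows that the target is identified.

#### C.2 Rejecting machines

Suppose that $\mathsf M$ rejects, and let $z_*$ be the last configuration reached from $z_0$. Let $\mathcal C$ be the set of configurations whose sequence of successors reaches $z_*$, including $z_*$ itself.

Lengths never decrease, so $\mathcal C$ is finite. It contains $z_0$ and is closed under predecessors. It is also closed under successors, since successors are unique and $z_*$ has none. No member of $\mathcal C$ contains the state $q_+$. Define the regular language

$$
\mathcal L_0=(\{\bullet\}\cup\mathcal C)^*\subseteq\Theta^* .
$$

**Step 1: $\mathcal L_0$ is closed under all rules, in both directions.** Consider an occurrence of a side of a rule in a word of $\mathcal L_0$.

- For (R1), the letter $\bullet$ occurs in no configuration, so $\bullet\bullet$ can be replaced by $z_0\in\mathcal C$. Conversely, $\triangleright$ begins a configuration and $\dashv$ ends it. An occurrence of $(q_0,\triangleright)\dashv$ is thus a whole configuration, and it can be replaced by $\bullet\bullet$.
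- For (R2) and (R3), the first letter of either side belongs to a configuration and is not its last letter. The occurrence therefore lies inside one configuration. The machine neither erases nor creates $\triangleright$, so the replacement is again a configuration. It is the successor or a predecessor of the original one.
- For (R4), a configuration and a following $\bullet$ are replaced by the successor of that configuration, or conversely.
- For (R5), neither side occurs, because no word of $\mathcal L_0$ contains $F$ or $q_+$.

**Step 2: definition of $\mathcal L$.** We define five kinds of *tokens*. Each is a word of length one or two over $\Omega$ and has an *image* in $\Theta^*$.

| Kind | Token | Image |
|---|---|---|
| (a) | $[1,a]$, for $a\in\Theta$ | $a$ |
| (b) | $(0,\emptyset)$ | $\bullet$ |
| (c) | $[0,r^L][0,r^R]$, for a rule $r$ | the left side of $r$ |
| (d) | $(1,D)(1,D')$, for a template $(D,D')$ of type (T2) | $\bullet\bullet$ |
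| (e) | $(1,D)$, for a template $D$ of type (T3) | $\bullet$ |

Let $\mathcal L$ be the set of concatenations of tokens whose concatenated images belong to $\mathcal L_0$. It is regular, because regular languages are closed under homomorphisms and inverse homomorphisms.

No token contains $(1,\emptyset)$, which gives condition 3 of Proposition 2. The state $(0,\emptyset)$ occurs only as token (b), and $\bullet w\in\mathcal L_0$ if and only if $w\in\mathcal L_0$. This gives condition 2, since $\mathcal L$ contains the empty word.

**Step 3: $\mathcal L$ is closed under moves.** In a word of $\mathcal L$, a cell with label $0$ has $\Delta$ equal to $\emptyset$, $\{r^L\}$ or $\{r^R\}$ for some rule $r$. A cell with label $1$ has either $\Delta=\{a\}$ with $a\in\Theta\setminus\{F\}$, or a two-element set $\Delta$ from a token (d) or (e). We consider each type of template.

*Type (T1).* The only occurring states with $\Delta\subseteq\{\bullet\}$ are $(0,\emptyset)$ and $[1,\bullet]$. The move interchanges these tokens, and they have the same image.

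*Type (T3).* The only occurring states with $\Delta\subseteq D$ are $(0,\emptyset)$ and $(1,D)$. The move again interchanges two tokens with the same image.

*Type (T2).* Let $D=\{a_1,r^L\}$ and $D'=\{a_2,r^R\}$, and suppose that the move applies to $(i,\Delta)(i,\Delta')$.

If $i=0$, then $\Delta\in\{\emptyset,\{r^L\}\}$ and $\Delta'\in\{\emptyset,\{r^R\}\}$. The states $[0,r^L]$ and $[0,r^R]$ occur only next to each other, in that order. There are thus two cases.

- Both sets are empty. The move turns two tokens (b) into a token (d), and the image is unchanged.
- The two cells form the token (c) for $r$. The move turns it into $[1,a_1][1,a_2]$. One side of $r$ is replaced by a side of $r$ in the image, which stays in $\mathcal L_0$ by Step 1.

If $i=1$, then $\Delta\in\{\{a_1\},D\}$ and $\Delta'\in\{\{a_2\},D'\}$. If $\Delta=D$, the first cell begins a token (d), so $\Delta'$ has two elements and equals $D'$. Likewise, $\Delta'=D'$ forces $\Delta=D$. There are again two cases.

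- The two cells form a token (d). The move turns it into two tokens (b), and the image is unchanged.
- The two cells are $[1,a_1][1,a_2]$. The move turns them into the token (c) for $r$, and the image stays in $\mathcal L_0$ by Step 1.

This proves condition 1. Proposition 2 shows that the target is not identified.

#### C.3 Undecidability

We use the following classical fact. No algorithm halts on every Turing machine, answers yes on all machines that accept the blank tape, and answers no on all machines that reject it. This is the recursive inseparability of the sets $\{n:\varphi_n(n)=0\}$ and $\{n:\varphi_n(n)=1\}$, where $\varphi_n$ is the $n$th partial computable function (Rogers, 1967), with the input built into the machine.

A decision procedure for identification, applied to $\mathcal D(\mathsf M)$, would be such an algorithm. $\blacksquare$

### Appendix D. Further proofs

#### D.1 Proof of Corollary 1

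Fix the sizes of all state spaces. The existence of two positive Markov laws that agree on the studies and differ on the target is then a first-order sentence over the real numbers. Such sentences are decidable (Tarski, 1951). Running through all sizes shows that the non-identified instances are recursively enumerable.

If the identified instances were also recursively enumerable, identification would be decidable. It would also be decidable if the sizes to be searched had a computable bound. Both possibilities contradict Theorem 1. $\blacksquare$

#### D.2 Proof of Corollary 2

For part 1, add to $\mathcal D(\mathsf M)$ a binary root $A$ with an arrow into $Y_{c_0}$, and include $A$ in every study. Since $A$ is a root, $P\{Y_V\mid\mathrm{do}(A=a)\}=P(Y_V\mid A=a)$.

Suppose that $\mathsf M$ accepts and that two laws agree on the enlarged studies. Their conditional laws given $A=a$ are Markov to the original graph and agree on the original studies. Theorem 1 therefore identifies the query. If $\mathsf M$ rejects, extend the two counterexample laws by an independent fair coin $A$ that has no effect.

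For part 2, add instead a root $A\in\{0,1\}$ and an outcome $Y^*\in\{0,1\}$ whose parents are $A$ and $Y_V$. Keep the original studies, and supply the experimental distribution

$$
m(a,y)=P\{Y^*=1\mid\mathrm{do}(A=a,Y_V=y)\}.
$$

The average treatment effect is $\tau=\sum_yP(Y_V=y)\{m(1,y)-m(0,y)\}$. It is identified if $\mathsf M$ accepts.

If $\mathsf M$ rejects, extend both laws of Appendix A by a fair coin $A$ and by $m(a,y)=1/2+(a/4)\prod_vy_v$. All inputs then agree. However, $\tau=E(\prod_vY_v)/4$ differs between the two laws by (A.2).

In both parts, the argument of Appendix C.3 completes the proof. $\blacksquare$

#### D.3 Proof of Corollary 3

Introduce one relation symbol $G_v$ for each vertex of $\mathcal N_3$, with arguments indexed by $\mathcal E(v)$. For $W\in\mathcal W\cup\{V\}$, consider the conjunctive query

$$
Q_W(x_{\partial W})=\exists x_{I(W)}\ \bigwedge_{v\in W}G_v(x_{\mathcal E(v)}).
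$$

The views are the $Q_W$ for the blocks of $\mathcal D(\mathsf M)$, and the Boolean query is $Q_V$.

Given two finite databases, let every root be uniform on a common finite domain containing both. Let $g^i_v$ be the multiplicity function of $G_v$ in database $i$. The multiplicities returned by $Q_W$ are then $\Phi_W(g^i)$ times a positive constant that does not depend on $i$. If $\mathsf M$ accepts, Appendices C.1 and B.1 show that the views determine $Q_V$.

If $\mathsf M$ rejects, Appendices C.2 and B.2 give two families with values in $\{0,1\}$. Regarded as databases, they agree on all views and differ on $Q_V$. Appendix C.3 now applies. $\blacksquare$

#### D.4 General state spaces

Let $\mathsf M$ accept, and consider two Markov laws on standard Borel spaces that agree on all studies. For measurable sets $A_v$, take $g_v^i=P^i(Y_v\in A_v\mid X_{\mathcal E(v)})$. Then (1) holds almost surely, and the proof of (B.1) is unchanged.

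Let $\mu_j$ be the law of $X_{e_j}$. Replace $K_j^i$ by the integral operator from $L^2(\mu_j)$ to $L^2(\mu_{j-1})$ whose kernel is the conditional expectation in its definition. This kernel is bounded, so the operator is Hilbert–Schmidt. Hence $K^i$ is of trace class, and $H\{(i,\emptyset)^{3k}\}=\operatorname{tr}\{(K^i)^k\}$ as before.

By Lidskii's theorem, the trace of a trace class operator is the absolutely convergent sum of its eigenvalues, counted with algebraic multiplicity (Simon, 2005). Thus (B.2) holds. The function

$$
z\longmapsto\sum_{\lambda\ne0}\frac{\{m_0(\lambda)-m_1(\lambda)\}\lambda^{k_0}}{1-\lambda z}
$$

is meromorphic on $\mathbb C$, and by (B.2) all its Taylor coefficients at zero vanish. It therefore has no poles, so $m_0(\lambda)=m_1(\lambda)$ for every $\lambda\ne0$. Hence $\operatorname{tr}K^0=\operatorname{tr}K^1$.

The two laws of $Y_V$ thus agree on all measurable rectangles, and they are equal. $\blacksquare$
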